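\documentclass[11pt]{article}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\hk}{\mathsf{p}}
\newcommand{\jj}{\mathsf{j}}
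\newcommand{\fa}{\mathfrak{a}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bone}{\mathbf{1}}
\newcommand{\tn}[1]{[\![#1]\!]}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}
\title{The sharp rate of convergence for approximations of SPDEs with distributional drift}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The explicit finite difference scheme for the stochastic heat equation with additive space-time white noise is shown to converge with strong rate exactly $1/2$ in space and $1/4$ in time, for every drift in $\cC^\alpha$ with $\alpha>-3/2$. The error bound fails for $\alpha<-3/2$. The proof also gives strong existence and pathwise uniqueness for all $\alpha>-3/2$. It rests on a second order expansion of each frequency block of the drift.
\end{abstract}

\tableofcontents

\section{Introduction}
We study the equation
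\begin{equation}\label{eq:spde}
\partial_tu=\Delta u+b(u)+\xi\quad\text{on }(0,1]\times\T,\qquad u_0=\psi,
\end{equation}
where $\T=\R/\Z$, $\xi$ is a space-time white noise, and $b$ belongs to the Besov space $\cC^\alpha=B^\alpha_{\infty,\infty}(\R)$ with $\alpha<0$. Strong well-posedness is known for $\alpha>-1$ and for finite measures \cite{ABLM}. Weak well-posedness is known for $\alpha>-3/2$ \cite{ABLM,BM}.

For bounded measurable $b$, Butkovsky, Dareiotis and Gerencs\'er \cite{BDG} proved that the explicit finite difference scheme converges with spatial rate $1/2-\eps$. Goudenège, Haress and Richard \cite{GHR} treated distributions by mollifying the drift in the scheme. They obtained the rate $\frac1{2(1-\alpha)}-\eps$ for $\alpha\in(-1,0)$, and a non-explicit positive rate for finite measures. We show that the rate does not deteriorate anywhere in the range of weak well-posedness, and that no $\eps$ is lost. Precise statements are in Section \ref{sec:formulation}.

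\begin{theorem}
Let $b\in\cC^\alpha$ with $\alpha>-3/2$ and let $\psi\in\cC^{1/2}(\T)$. Then \eqref{eq:spde} has a unique strong solution, and the strong error of the explicit finite difference scheme with mesh size of order $1/n$ is of exact order $n^{-1/2}$. For $\alpha<-3/2$ the error estimate fails.
\end{theorem}

In particular, the rate is $1/2$ for the skew stochastic heat equation, where $b$ is a multiple of the Dirac mass. For bounded $b$ the scheme needs no mollification.

The proofs in \cite{BDG,GHR} compare the drift integrals of the solution and of the scheme by a first order sewing argument, which is confined to $\alpha\ge-1$. We instead join the equation and the scheme by a path of Volterra equations, and estimate the derivative along this path by a second order expansion.

\subsection{Literature}
The scheme goes back to Gy\"ongy \cite{Gy}, who proved the rate $1/2$ for Lipschitz $b$. Davie and Gaines \cite{DG} showed that this rate is optimal for $b=0$. For smooth drifts, schemes that sample other functionals of the noise can be faster \cite{DGK,AGK}. The closest earlier result is \cite{GHR}, whose bound contains the term $\|b^n\|_\infty n^{-1/2+\eps}$, with $b^n$ the mollified drift. It is suggested there that this bound cannot be improved. Our result removes the factor $\|b^n\|_\infty$.

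Well-posedness for bounded $b$ is due to Gy\"ongy and Pardoux \cite{GP}, and measure-valued drifts first appear in \cite{BZ}. Butkovsky and Mytnik \cite{BM} proved weak uniqueness for $\alpha>-3/2$. To our knowledge, strong existence and pathwise uniqueness for general $b\in\cC^\alpha$ with $\alpha\in(-3/2,-1]$ were open. We use \cite{BM} only to pass from strong existence to pathwise uniqueness.

Several ingredients are borrowed. Freezing the drift on a short time window and splitting into martingale and conditional mean is the mechanism of L\^e's stochastic sewing \cite{Le}, as used in \cite{ABLM,BDG}. Matching the window to a frequency is in the spirit of \cite{DR}. The cancellation in Lemma \ref{lem:twopoint} is an analogue of the fact that a resonant product of a function and its derivative is a total derivative, which is familiar from one-dimensional SDEs with distributional drift \cite{DD}.

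\subsection{Notation}
Points of $Q=[0,1]\times\T$ are written $z=(t,x)$, $z'=(t',x')$, and so on, and $|x-x'|$ is the distance on $\T$. The heat kernel of $\partial_t-\Delta$ on $\T$ is $p_t$, its semigroup is $\cP_t$, and $\hk(z,z')=\bone_{t'<t}\,p_{t-t'}(x-x')$. Convolution with the centred Gaussian law of variance $v$ on $\R$ is denoted by $\cP^\R_v$.

We fix a complete filtration $(\cF_t)$ such that the restriction of $\xi$ to $[0,t]$ is $\cF_t$-measurable and its restriction to $[t,\infty)$ is independent of $\cF_t$. We write $\E^s=\E(\cdot|\cF_s)$, $\|\cdot\|_q=\|\cdot\|_{L_q(\Omega)}$, and $\|X\|_{q|s}=\operatorname{ess\,sup}(\E^s|X|^q)^{1/q}$. The last norm is non-decreasing in $s$. For $p\ge2$,
\begin{equation}\label{eq:holder}
\|\E^s(XY)\|_p\le\|X\|_{2|s}\|Y\|_p .
\end{equation}

The letters $m,\ell$ denote numbers in $\{1,2,4,\dots\}$, and the spectrum of a function on $\R$ is the support of its Fourier transform. Let $f_{\le m}$ be the Littlewood--Paley truncation of $f$, given by a smooth multiplier equal to $1$ on $[-m,m]$ and supported in $[-2m,2m]$. Put $f_1=f_{\le1}$ and $f_m=f_{\le m}-f_{\le m/2}$ for $m\geq2$, so that $\|f\|_{\cC^\alpha}=\sup_mm^{-\alpha}\|f_m\|_\infty$.

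A bounded $f$ with spectrum in $\{|\zeta|\ge\lambda\}$ is the $j$-th derivative of a function bounded by $N(j)\lambda^{-j}\|f\|_\infty$. Integration by parts therefore gives, for every $j\ge1$,
\begin{equation}\label{eq:osc}
\|\cP_v^\R f\|_\infty\le N(j)(\lambda^2v)^{-j/2}\|f\|_\infty .
\end{equation}
We write $\lesssim$ for inequality up to a constant, and $\asymp$ if this holds in both directions.

\subsection{Formulation}\label{sec:formulation}
We use the notion of solution from \cite{ABLM,BM}.

\begin{definition}
A continuous adapted field $u$ is a \emph{solution} of \eqref{eq:spde} if
\[
\cK(z):=u(z)-\cP_t\psi(x)-\int\hk(z,z')\,\xi(dz')=\lim_{j\to\infty}\int\hk(z,z')\,b^j(u(z'))\,dz',
\]
uniformly on $Q$ in probability, whenever $b^j\in C_b^\infty$ are bounded in $\cC^\alpha$ and converge to $b$ in $\cC^{\alpha'}$ for all $\alpha'<\alpha$. It is of class $\cV(5/8)$ if $\|\cK_t(x)-\cP_{t-s}\cK_s(x)\|_q\le N(q)(t-s)^{5/8}$ for all $q\ge2$, $s<t$ and $x$.
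\end{definition}

Fix $c\in(0,1/2)$. Let $h=c(2n)^{-2}$, $\Pi_n=(2n)^{-1}\Z/\Z$, and $Q_n=(h\Z\cap[0,1])\times\Pi_n$. The \emph{cell} of a gridpoint $(t,x)$ is $[t,t+h)\times[x,x+(2n)^{-1})$. Given an $\cF_0$-measurable $\psi^n:\Pi_n\to\R$, the scheme is $u^n_0=\psi^n$ and
\begin{equation}\label{eq:scheme}
u^n_{t+h}(x)=u^n_t(x)+h\Delta_nu^n_t(x)+h\,b^n(u^n_t(x))+2n\,\xi(\text{cell of }(t,x)),
\end{equation}
where $\Delta_nf(x)=(2n)^2\big(f(x+\frac1{2n})-2f(x)+f(x-\frac1{2n})\big)$.

\begin{assumption}\label{ass:main}
We have $\alpha\in(-3/2,0)$, $\beta\in(0,1/2]$, $p\ge2$, and $\psi$ is $\cF_0$-measurable with $\|\psi\|_{L_p(\Omega;\cC^\beta(\T))}\le K$. Moreover, one of the following holds:
\begin{enumerate}[(A)]
\item $\|b\|_{\cC^\alpha}\le K$ and $b^n=\cP^\R_{1/n}b$;
\item $b$ is measurable, $|b|\le K$, and $b^n=b$.
\end{enumerate}
\end{assumption}

\begin{theorem}\label{thm:wp}
Under Assumption \ref{ass:main}, the solutions of \eqref{eq:spde} with drift $b_{\le m}$ converge in $L_p(\Omega)$, uniformly on $Q$, to a solution $u$ of class $\cV(5/8)$. It is adapted to the filtration generated by $\psi$ and $\xi$, and in case (B) it is the classical mild solution. If $\psi$ is deterministic, every solution of class $\cV(5/8)$ driven by $\xi$ equals $u$.
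\end{theorem}

\begin{theorem}\label{thm:main}
Under Assumption \ref{ass:main} there is $N=N(c,p,\alpha,\beta,K)$ such that for all $n$
\begin{equation}\label{eq:main}
\max_{(t,x)\in Q_n}\|u_t(x)-u^n_t(x)\|_p\le N\Big(n^{-\beta}+\max_{x\in\Pi_n}\|\psi(x)-\psi^n(x)\|_p\Big).
\end{equation}
\end{theorem}

Case (B) with $\beta=1/2-\eps$ gives the main theorem of \cite{BDG}. The choice $\beta=1/2$ gives the sharp rate.

\begin{theorem}\label{thm:sharp}
\begin{enumerate}[(i)]
\item Under Assumption \ref{ass:main}, for all large $n$, all $(t,x)\in Q_n$ with $t>0$, and every $U$ measurable with respect to $\cF_0$ and the values of $\xi$ on the cells, one has $\|u_t(x)-U\|_2\ge N^{-1}n^{-1/2}$.
\item Let $\alpha<-3/2$. There is $\gamma<1/2$ with the following property. For each large $n$ there are a smooth $b$ and a random $\psi$ such that, with $b^n=\cP_{1/n}^\R b$ and $\psi^n=\psi|_{\Pi_n}$, the left-hand side of \eqref{eq:main} is at least $N^{-1}n^{-\gamma}$. Here $N$ is independent of $n$, and $\|b\|_{\cC^\alpha}$ and $\|\psi\|_{L_q(\Omega;\cC^\beta)}$ are bounded uniformly in $n$ for every $q<\infty$ and $\beta<1/2$.
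\end{enumerate}
\end{theorem}

\begin{remark}
By (ii), the estimate \eqref{eq:main} is false for $\alpha<-3/2$ and $\beta\in(\gamma,1/2)$. We do not treat the endpoint $\alpha=-3/2$, multiplicative noise, or systems. The proof of Lemma \ref{lem:Xi} uses that the equation is scalar.
\end{remark}

\section{Estimates on heat kernels and stochastic convolutions}
By embedding we may assume $\alpha\in(-3/2,-1)$. We set
\[
\eps=\tfrac1{10}(\alpha+\tfrac32),\qquad\delta=\tfrac18(\alpha+\tfrac32),\qquad\rho_m=m^{-4+\eps}.
\]
In time $\rho_m$ the noise moves the solution by about $\rho_m^{1/4}$, slightly more than the wavelength $1/m$.

\subsection{Definitions}
Let $P_J(i)$ be the $J$-step transition probability of the walk on $\Z$ that jumps by $\pm1$ with probability $c$ each and otherwise stays put. If $z$ lies in the cell of $(jh,\frac i{2n})$ and $z'$ in the cell of $(j'h,\frac{i'}{2n})$, put
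\[
\hk^n(z,z')=\bone_{j'<j}\;2n\sum_{l\in\Z}P_{j-j'-1}(i-i'+2nl).
\]
We extend $u^n$ and $\psi^n$ as constants on cells. Iterating \eqref{eq:scheme} gives
\begin{equation}\label{eq:mildscheme}
u^n(z)=\int_\T\hk^n(z,(-h,x'))\psi^n(x')\,dx'+\int_Q\hk^n(z,z')\big(b^n(u^n(z'))\,dz'+\xi(dz')\big).
\end{equation}

A \emph{test function} on $[S,S+T]\subset[0,1]$ is a deterministic $\varphi:[S,S+T]\times\T\to\R$ with
\[
\tn\varphi:=\sup_t\,(S+T-t)^{1/4}\|\varphi(t,\cdot)\|_{L_1(\T)}+\|\varphi\|_{L_2}<\infty .
\]
This norm does not increase under restriction to a subinterval. We abbreviate $\int\varphi(z)Y(z)\,dz$ to $\int\varphi Y$. For any subinterval $J$,
\begin{equation}\label{eq:test}
\int_J\|\varphi(t,\cdot)\|_{L_1}dt\lesssim\tn\varphi|J|^{3/4},\qquad
\int\|\varphi(t,\cdot)\|_{L_1}(t-S)^{-1/4}dt\lesssim\tn\varphi T^{1/2}.
\end{equation}

For $\rho>0$, we call $(z,z')$ a \emph{$\rho$-pair} if $t\ge2\rho$ and $t-\rho\le t'\le t$. For such a pair and a field $Y$ we write
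\[
\omega=1+\rho^{-1/2}|x-x'|,\qquad Y^+=\tfrac12\big(Y(z)+Y(z')\big),\qquad Y^-=Y(z)-Y(z').
\]

Until Section \ref{sec:proof} we study a family of equations indexed by $\theta\in[0,1]$:
\begin{equation}\label{eq:family}
u(z)=I(z)+\int_Qk(z,z')\big(B(z')\,dz'+\xi(dz')\big),\qquad B=g(u)+\theta\eta,
\end{equation}
where $k=\hk+\theta\dot k$, $g=g^0+\theta\dot g$ and $I=I^0+\theta\dot I$. A dot always denotes $\partial_\theta$. The data satisfy the following, for some $M,D,E\ge0$.

\begin{assumption}\label{ass:family}
\begin{enumerate}[(a)]
\item Either $\dot k=0$, in which case we set $h=0$, or $\dot k=\hk^n-\hk$ and $h=c(2n)^{-2}\le h_0$. Here $h_0=h_0(c,\alpha)$ is sufficiently small. In both cases $h^{1/4}\le D$.
\item For all $\theta$ we have $\|g\|_{\cC^\alpha}\le M$ and $\|\dot g\|_{\cC^{\alpha-1}}\le D$. There is $m_*$ with $\rho_{m_*}\ge h^{1-\eps/8}$ such that $g_m=0$ for all $m>m_*$ and all $\theta$.
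\item The field $\eta$ is adapted and independent of $\theta$. It satisfies $|\eta|\le M$, and $\|\int\varphi\eta\|_p\le D\tn\varphi T^{1/2}$ for all test functions.
\item The field $I$ is $\cF_0$-measurable with $\sup_Q|I|\in L_p$, and $\|\dot I(z)\|_p\le E$. For all $\rho\ge h$ and all $\rho$-pairs,
\[
\|\dot I^-\|_p\le E\omega\rho^{1/4}t^{-1/4},\qquad D\|I^-\|_p\le E\omega\rho^{1/2}t^{-1/4}.
\]
\end{enumerate}
\end{assumption}

Blocks of $g$ are always indexed by $m,\ell\le m_*$. Implicit constants may depend on $c,\alpha,M,p$ and on a moment exponent $q\ge2$, but not on $\theta,n,m_*,D,E$. By Bernstein's inequality and the choice of $\eps$ and $\delta$, for $j\le10$,
\begin{equation}\label{eq:blocks}
\|g_m^{(j)}\|_\infty\lesssim\rho_m^{\delta-(3+2j)/8},\qquad\|\dot g_m^{(j)}\|_\infty\lesssim D\rho_m^{\delta-(5+2j)/8}.
\end{equation}

Since $g\in C_b^\infty$, Picard iteration and Gronwall's lemma show that \eqref{eq:family} has a unique adapted solution. They also show that $\theta\mapsto u(z)$ is $C^1$ in $L_p(\Omega)$, with derivative bounded uniformly in $(\theta,z)$ by a constant depending on $g$. This justifies exchanging $\partial_\theta$ with integrals and conditional expectations below.

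\subsection{Discrete and continuous heat kernel bounds}
Put $\jj(\tau)=1\wedge(h/\tau)^{1/2}$ and $\Gamma_\tau(x)=\tau^{-1/2}e^{-c_0|x|/\sqrt\tau}$, with $c_0=c_0(c)>0$ small. The next lemma is a form of the local central limit theorem.

\begin{lemma}\label{lem:kernel}
For $\tau=t-t'\in(0,2]$ one has $|\hk^n(z,z')-\hk(z,z')|\lesssim\jj(\tau)(\Gamma_\tau+\Gamma_{\tau\vee h})(x-x')$.
\end{lemma}
\begin{proof}
For $\tau<4h$ use $\hk\lesssim\Gamma_\tau$ and $\hk^n\lesssim\Gamma_h$. For $\tau\ge4h$ let $\chi(\zeta)=1-2c+2c\cos\zeta$. Since $c<1/2$, there is $c_1>0$ such that for $|\Re\zeta|\le\pi$ and $|\Im\zeta|\le1$,
\[
|\chi(\zeta)|\vee|e^{-c\zeta^2}|\le e^{-c_1(\Re\zeta)^2+N(\Im\zeta)^2},\qquad|\chi(\zeta)-e^{-c\zeta^2}|\lesssim|\zeta|^4 .
\]
In the Fourier inversion formulas for $\chi^J$ and $e^{-cJ\zeta^2}$, move the contour to $\Im\zeta=\pm J^{-1/2}$, with sign opposite to that of $i$. This gives
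\[
\big|P_J(i)-(4\pi cJ)^{-1/2}e^{-i^2/(4cJ)}\big|\lesssim J^{-3/2}e^{-|i|/\sqrt J}.
\]
After multiplication by $2n$, the Gaussian term is the heat kernel on the line at $(Jh,\frac i{2n})$. Passing from this point to $z-z'$ changes time by at most $2h$ and space by at most $\frac1{2n}$. The resulting error is $\lesssim(h/\tau)^{1/2}\Gamma_\tau$. Periodising finishes the proof.
\end{proof}

We list the consequences of the lemma and of the Gaussian bounds on $p_t$ and its derivatives. With $\tau=t-t'$, the $L_1$ norm of $k(z,z')$ in either $x$ or $x'$ is $\lesssim1$, and its $L_2$ norm in $x'$ is $\lesssim\tau^{-1/4}$. The same bounds hold for $\dot k$ with an extra factor $\jj(\tau)\le D\tau^{-1/4}$. Hence, on any $[S,S+T]\subset[0,t]$,
\begin{equation}\label{eq:ktest}
\tn{k(z,\cdot)}\lesssim T^{1/4},\qquad\tn{\dot k(z,\cdot)}\lesssim h^{1/4}\le D .
\end{equation}
For $\rho\ge h$ we have
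\begin{equation}\label{eq:kmass}
\int_{t'>t-\rho}|k(z,z')|\,\omega^2dz'\lesssim\rho,\qquad\int_{t'>t-\rho}|\dot k(z,z')|\,\omega^2dz'\lesssim D\rho^{3/4}.
\end{equation}
Finally, let $(z,z')$ be a $\rho$-pair with $\rho\ge h$, let $\sigma\ge2\rho$, and put $k^-=k(z,\cdot)-k(z',\cdot)$. At a time $t-\tau\le t-\sigma$, the $L_1$ norms of $k^-$ and $\dot k^-$ are $\lesssim\omega(\rho/\tau)^{1/2}$ and $\lesssim(h/\tau)^{1/2}$, respectively. Their $L_2$ norms carry an extra factor $\tau^{-1/4}$. Thus on $[t-\sigma',t-\sigma]$, with $\sigma\le\sigma'\lesssim\sigma$,
\begin{equation}\label{eq:kdiff}
\tn{k^-}\lesssim\omega\rho^{1/2}\sigma^{-1/4},\qquad\tn{\dot k^-}\lesssim D\rho^{1/4}\sigma^{-1/4}.
\end{equation}

\subsection{Gaussian averages}
For $s\le t$ let $O_s(z)=\int_{t''>s}k(z,z'')\,\xi(dz'')$. This Gaussian field is independent of $\cF_s$. By \eqref{eq:ktest}, $\|O_s(z)\|_q\lesssim(t-s)^{1/4}$ and $\|\dot O_s(z)\|_q\lesssim D$.

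\begin{lemma}\label{lem:cov}
There is $C_1=C_1(c)$ such that $\Var O_s(z)\asymp(t-s)^{1/2}$ whenever $t-s\ge C_1h$. Let $\rho\gtrsim\rho_{m_*}$. Then $|\partial_\theta\Cov(O_s(z),O_s(z'))|\lesssim D\rho^{1/4}$ for all $z,z'$. If $(z,z')$ is a $\rho$-pair and $t-s\ge2\rho\ge C_1h$, then
\[
\Var O_s^+\asymp(t-s)^{1/2},\qquad|\Cov(O_s^+,O_s^-)|\lesssim\rho^{1/2}.
\]
\end{lemma}
\begin{proof}
At $\theta=0$ the standard deviations of $O_s(z)$ and $O_s^+$ are $\asymp(t-s)^{1/4}$; for $O_s^+$ this uses $\hk\ge0$. Changing $\theta$ alters them by $O(h^{1/4})$. The derivative of any covariance is
\[
\lesssim\int_0^1\jj(\tau)\tau^{-1/2}d\tau\lesssim h^{1/2}\log(1/h)\lesssim h^{1/4}\rho^{1/4}\lesssim\rho^{1/2},
\]
by Assumption \ref{ass:family}(b). Finally, $2\Cov(O_s^+,O_s^-)=\Var O_s(z)-\Var O_s(z')$. At $\theta=0$ this equals $\int_{t'-s}^{t-s}\|p_\tau\|_{L_2}^2d\tau\lesssim\rho^{1/2}$, and the last display controls its dependence on $\theta$.
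\end{proof}

For a centred Gaussian vector $G$ with covariance matrix $C(\theta)$ we shall use the identity
\begin{equation}\label{eq:price}
\partial_\theta\E H(y+G)=\E\Big[\dot H+\tfrac12\sum_{i,j}\dot C_{ij}\partial_i\partial_jH\Big](y+G).
\end{equation}

\begin{lemma}\label{lem:nonres}
There is a dyadic $C_0=C_0(c)\ge2$ such that the following holds. Let $m\ge2$ and $f\in\{g_m,g_m'\}$. Let $\tilde f\in\{1,g_\ell,g_\ell'\}$ with $\ell\le m/C_0$. Suppose $t_1-s\ge C_0^{-4}\rho_m/2$ and $t_2\ge s$. Then
\[
R(y_1,y_2)=\E\big[f(y_1+O_s(z_1))\,\tilde f(y_2+O_s(z_2))\big]
\]
satisfies $|R|+|\nabla R|\lesssim\rho_m^3$ and $|\partial_\theta R|\lesssim D\rho_m^3$.
\end{lemma}
\begin{proof}
For $h_0$ small we have $t_1-s\ge C_1h$. Write $O_s(z_2)=\kappa O_s(z_1)+G$, with $G$ independent of $O_s(z_1)$. Only the noise on $[s,t_1]$ contributes to the covariance. So \eqref{eq:ktest} and Lemma \ref{lem:cov} give $|\kappa|\le\kappa_0(c)$.

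Take $C_0\ge8\kappa_0$. Then $w\mapsto f(y_1+w)\tilde f(y_2+G+\kappa w)$ has spectrum in $\{|\zeta|\ge m/4\}$. Since $m^2\Var O_s(z_1)\gtrsim m^{\eps/2}$, the bound \eqref{eq:osc} gains an arbitrary power of $1/m$. By \eqref{eq:price}, the derivatives of $R$ are sums of expectations of the same type.
\end{proof}

On $\R^2$ we use the coordinates $y^+=(y_1+y_2)/2$ and $y^-=y_1-y_2$, so that $\partial_1=\frac12\partial_++\partial_-$.

\begin{lemma}\label{lem:twopoint}
Let $\rho=\rho_\ell/2$ and $r=\rho^{1/4}$. Let $(z,z')$ be a $\rho$-pair and $2\rho\le\sigma\le t$. Put
\[
\langle H\rangle(y)=\E H\big(y_1+O_{t-\sigma}(z),\,y_2+O_{t-\sigma}(z')\big).
\]
Suppose that the derivatives of $H$ of order $j\le4$ are bounded by $Ar^{-j}$. Then
\begin{equation}\label{eq:G1}
|\partial_+^i\partial_-^j\langle H\rangle|\lesssim A\sigma^{-i/4}r^{-j},\qquad i+j\le4 .
\end{equation}
If moreover $H(y_1,y_2)=H(y_2,y_1)$, then
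\begin{equation}\label{eq:G2}
|\partial_+^i\langle\partial_1H\rangle(y)|\lesssim A\sigma^{-i/4}\big(\sigma^{-1/4}+r^{-2}|y^-|\big),\qquad i=0,1 .
\end{equation}
\end{lemma}
\begin{proof}
Write $O^-_{t-\sigma}=\kappa O^+_{t-\sigma}+G$, with $G$ centred Gaussian and independent of $O^+_{t-\sigma}$. Lemma \ref{lem:cov} gives $|\kappa|\lesssim r^2\sigma^{-1/2}$. Split $\partial_+=(\partial_++\kappa\partial_-)-\kappa\partial_-$. The first operator can be integrated by parts against the density of $O^+_{t-\sigma}$, at the cost $\sigma^{-1/4}$. The second costs $|\kappa|r^{-1}\lesssim\sigma^{-1/4}$. This proves \eqref{eq:G1}.

For \eqref{eq:G2}, the term $\frac12\partial_+\langle H\rangle$ is covered by \eqref{eq:G1}. By symmetry, $\partial_-H$ is odd in $y^-$, and it stays odd after averaging over $G$. Hence
\[
|\E(\partial_-H\,|\,O^+_{t-\sigma})|\lesssim Ar^{-2}|y^-+\kappa O^+_{t-\sigma}|,\qquad\text{where }\|\kappa O^+_{t-\sigma}\|_2\lesssim r^2\sigma^{-1/4}.
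\]
This gives the case $i=0$. For $i=1$, split $\partial_+$ as above. The first part follows from the last display and integration by parts. The second is $\lesssim|\kappa|Ar^{-2}\lesssim A\sigma^{-1/2}$.
\end{proof}

\section{The interpolation strategy}
\subsection{Overview}
Theorems \ref{thm:wp} and \ref{thm:main} will follow from one stability estimate.

\begin{proposition}\label{prop:stab}
Under Assumption \ref{ass:family}, $\sup_{z,\theta}\|\dot u(z)\|_p\lesssim D+E$.
\end{proposition}

For $0\le s\le t$ we freeze the drift at time $s$:
\[
Z_s(z)=\int_{t'>s}k(z,z')B(z')\,dz',\qquad X_s=u-Z_s,\qquad\mu_s=X_s-O_s .
\]
The field $\mu_s$ is $\cF_s$-measurable, so $X_s$ is Gaussian given $\cF_s$. For $t\ge\rho_m$ set $s=t-\rho_m$ and
\[
W_m(z)=g_m(u(z))-g_m(X_s(z)),\qquad\cM_m(z)=\E^sg_m(u(z)).
\]
Then
\begin{equation}\label{eq:decomp}
g_m(u)=\big(g_m(X_s)-\E^sg_m(X_s)\big)+\big(W_m-\E^sW_m\big)+\cM_m .
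\end{equation}
The first two terms are handled by martingale estimates. For the third, the direct bound on $\dot\cM_m$ has order $m^{-2-2\alpha}$, up to $\eps$. This is summable only for $\alpha>-1$.

We therefore expand further. Write $\ell\sim m$ if $C_0^{-1}\le\ell/m\le C_0$. Still with $s=t-\rho_m$, put
\begin{equation}\label{eq:XiLambda}
\begin{aligned}
\Xi_{m,\ell}(z)&=\int_{t'>t-\rho_{m\vee\ell}/2}k(z,z')\,\E^s\big[g_m'(X_s(z))\,g_\ell(X_s(z'))\big]\,dz',\\
\Lambda_m&=\cM_m-\sum_{\ell\sim m}\Xi_{m,\ell}.
\end{aligned}
\end{equation}
The remainder $\Lambda_m$ is of third order, and its derivative is summable (Section \ref{sec:Lambda}). The resonant terms $\Xi_{m,\ell}$ are explicit. Their time integrals are estimated by conditioning on earlier and earlier times (Section \ref{sec:Xi}). There the symmetry of $\Xi_{m,\ell}+\Xi_{\ell,m}$ gains the factor $1/m$ that preserves the rate $1/2$.

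\subsection{A priori bounds}
\begin{lemma}\label{lem:mart}
Let $\varphi$ be a test function on $[S,S+T]$ that vanishes for $t<S+\rho$.
\begin{enumerate}[(i)]
\item For an adapted field $Y$,
\[
\Big\|\int\varphi\,(Y-\E^{t-\rho}Y)\Big\|_q\lesssim\tn\varphi\rho^{1/2}T^{1/4}\sup_z\|Y(z)\|_q .
\]
\item Let $f\in C_b^\infty$ be affine in $\theta$, and let $J=\int\varphi\,\big(f(X_{t-\rho})-\E^{t-\rho}f(X_{t-\rho})\big)$. Then
\[
\|J\|_{q|S}\lesssim\tn\varphi\rho\|f'\|_\infty,\qquad
\|\dot J\|_p\lesssim\tn\varphi\Big(\rho\sup_z\|\partial_\theta[f'(X_{t-\rho}(z))]\|_p+D\rho^{3/4}\|f'\|_\infty\Big).
\]
\end{enumerate}
The suprema are over the support of $\varphi$.
\end{lemma}
\begin{proof}
(i) Cut time into intervals of length $\rho$. The integrals over the even intervals are martingale differences, and so are those over the odd ones. Apply the Burkholder--Davis--Gundy (BDG) and Minkowski inequalities, together with $\int\|\varphi(t,\cdot)\|_{L_1}^2dt\lesssim\tn\varphi^2T^{1/2}$.

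(ii) The Clark--Ocone formula and the stochastic Fubini theorem give $J=\int H(z')\,\xi(dz')$, where
\[
H(z')=\int_{0<t-t'<\rho}\varphi(z)\,k(z,z')\,\E^{t'}f'(X_{t-\rho}(z))\,dz .
\]
By Schur's test, the kernels $|k|\bone_{t-t'<\rho}$ and $|\dot k|\bone_{t-t'<\rho}$ define operators on $L_2(Q)$ of norms $\lesssim\rho$ and $\lesssim D\rho^{3/4}$. The BDG and Minkowski inequalities, applied to $H$ and $\dot H$, give both bounds.
\end{proof}

\begin{lemma}\label{lem:apriori}
For every test function on $[S,S+T]$,
\begin{equation}\label{eq:apriori}
\Big\|\int\varphi B\Big\|_{q|S}\lesssim\tn\varphi T^{3/8}.
\end{equation}
In particular $\|Z_s(z)\|_{q|s}\lesssim(t-s)^{5/8}$. If $h=0$, then $\|\int\varphi f(u)\|_q\lesssim\|f\|_{\cC^\alpha}\tn\varphi T^{3/8}$ for all $f\in C_b^\infty$.
\end{lemma}
\begin{proof}
Let $A$ be the best constant in \eqref{eq:apriori} for intervals of length at most $T_0$. It is finite since $B$ is bounded. Take $T\le T_0$. Let $f=g$, or let $h=0$ and $\|f\|_{\cC^\alpha}\le1$. In both cases $f$ satisfies the first bound in \eqref{eq:blocks}.

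By \eqref{eq:test}, the times $t<S+\rho_m$ contribute to $\int\varphi f_m(u)$ at most $N\tn\varphi(\rho_m\wedge T)^{3/4}\rho_m^{\delta-3/8}$. The sum of these over $m$ is $\lesssim\tn\varphi T^{3/8}$.

Other times occur only if $\rho_m<T$. For these put $X=X_{t-\rho_m}(z)$. By \eqref{eq:ktest},
\[
\|f_m(u)-f_m(X)\|_{q|S}\lesssim\rho_m^{\delta-5/8}A\rho_m^{5/8}=A\rho_m^\delta .
\]
By \eqref{eq:osc}, $|\E^{t-\rho_m}f_m(X)|\lesssim\rho_m$. By Lemma \ref{lem:mart}(ii), the fluctuation of $f_m(X)$ contributes $\lesssim\tn\varphi\rho_m^{3/8+\delta}$. Summing over $m$, we get
\[
\Big\|\int\varphi f(u)\Big\|_{q|S}\lesssim\tn\varphi\big(T^{3/8}+AT^{3/4}\big).
\]
Taking $f=g$ and using $|\eta|\le M$ gives $A\lesssim1+AT_0^{3/8}$. Hence $A\lesssim1$ for a small constant $T_0$. Longer intervals are cut into pieces of length at most $T_0$.
\end{proof}

Let $\cL(t_*)$ be the best constant such that
\[
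\Big\|\int\varphi\dot B\Big\|_p\le\cL(t_*)\tn\varphi T^{1/8}
\]
for all test functions on intervals $[S,S+T]\subset[0,t_*]$, with $\cL(0)=0$. It is finite because $\sup_z\|\dot B(z)\|_p<\infty$. We now fix $\theta$ and $t_*$, consider only times up to $t_*$, and set
\[
\cD=D+E+\cL(t_*).
\]
Since $\dot Z_s=\int_{t'>s}(\dot kB+k\dot B)$, the bounds \eqref{eq:ktest} and \eqref{eq:apriori} give
\begin{equation}\label{eq:dots}
\|\dot Z_s(z)\|_p\lesssim\cD(t-s)^{3/8},\qquad\|\dot u(z)\|_p+\|\dot X_s(z)\|_p+\|\dot\mu_s(z)\|_p\lesssim\cD .
\end{equation}
Together with \eqref{eq:blocks}, this shows that for $X\in\{u(z),X_s(z)\}$,
\begin{equation}\label{eq:blockdot}
\|\partial_\theta[g_m^{(j)}(X)]\|_p\lesssim\cD\rho_m^{\delta-(5+2j)/8}.
\end{equation}

\begin{lemma}\label{lem:W}
Let $t-s\lesssim\rho_\ell$ and $W=g_\ell(u(z))-g_\ell(X_s(z))$. Then
\[
\|W\|_{q|s}\lesssim\rho_\ell^{\delta-5/8}(t-s)^{5/8},\qquad\|\dot W\|_p\lesssim\cD\rho_\ell^{\delta-5/8}(t-s)^{3/8}.
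\]
Consequently, for $m\ge2$,
\begin{equation}\label{eq:Mcrude}
\|W_m\|_{q|t-\rho_m}+|\cM_m|\lesssim\rho_m^\delta,\qquad\|\dot W_m\|_p+\|\dot\cM_m\|_p\lesssim\cD\rho_m^{\delta-1/4}.
\end{equation}
\end{lemma}
\begin{proof}
The first bound follows from Lemma \ref{lem:apriori}. For the second,
\[
|\dot W|\le\|\dot g_\ell'\|_\infty|Z_s|+\|g_\ell''\|_\infty|Z_s|\big(|\dot\mu_s|+|\dot O_s|\big)+\|g_\ell'\|_\infty|\dot Z_s| .
\]
Use $\|Z_s\dot\mu_s\|_p\le\|Z_s\|_{p|s}\|\dot\mu_s\|_p$ and $\|Z_s\dot O_s\|_p\le\|Z_s\|_{2p}\|\dot O_s\|_{2p}$, and then \eqref{eq:dots}. For \eqref{eq:Mcrude}, note that $\cM_m-\E^{t-\rho_m}W_m$ is covered by Lemma \ref{lem:nonres} with $\tilde f=1$.
\end{proof}

\begin{lemma}\label{lem:incr}
Let $(z,z')$ be a $\rho$-pair with $\rho\ge h$, and let $r=\rho^{1/4}$. Suppose $2\rho\le\sigma\le\sigma'\le t$ and $\sigma'\lesssim\sigma$. Put $Y(\cdot)=\int_{t-\sigma'<t''<t-\sigma}k(\cdot,z'')B(z'')\,dz''$. Then
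\begin{align*}
\|Y^+\|_{q|t-\sigma'}&\lesssim\sigma^{5/8},&\|\dot Y^+\|_p&\lesssim\cD\sigma^{3/8},\\
\|Y^-\|_{q|t-\sigma'}&\lesssim\omega r^2\sigma^{1/8},&\|\dot Y^-\|_p&\lesssim\cD\omega r\sigma^{1/8},\\
D\|\mu_{t-\sigma}^-\|_p&\lesssim\cD\omega r^2\sigma^{-1/4},&\|\dot\mu^-_{t-\sigma}\|_p&\lesssim\cD\omega r\sigma^{-1/4}.
\end{align*}
\end{lemma}
\begin{proof}
The first two lines follow from \eqref{eq:apriori} and the definition of $\cL$, applied to the test functions in \eqref{eq:ktest} and \eqref{eq:kdiff}. For $\dot Y^-$ we also use $r\le\sigma^{1/4}$.

For the last line write $\mu^-_{t-\sigma}=I^-+\int_{t''<t-\sigma}k^-(B\,dz''+\xi(dz''))$. The term $I^-$ is covered by Assumption \ref{ass:family}(d). Cut the integral at the times $t-2^i\sigma$. Each drift piece is bounded by the second line, and each noise piece by the $L_2$ part of \eqref{eq:kdiff}. The resulting geometric series have the required sums.
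\end{proof}

\subsection{Estimate for $\Xi$}\label{sec:Xi}
\begin{lemma}\label{lem:Xi}
For every test function on $[S,S+T]\subset[0,t_*]$,
\[
\Big\|\int\varphi\sum_m\sum_{\ell\sim m}\bone_{t\ge S+\rho_m}\dot\Xi_{m,\ell}\Big\|_p\lesssim\cD\tn\varphi T^{1/2}.
\]
\end{lemma}
\begin{proof}
Fix $m\le\ell$ with $\ell\sim m$, and let $\rho=\rho_\ell/2$ and $r=\rho^{1/4}$. It suffices to bound the joint contribution of $(m,\ell)$ and $(\ell,m)$ by $N\rho^{2\delta}\cD\tn\varphi T^{1/2}$. We may assume $2\rho<T$, since otherwise this contribution vanishes.

For a function $\Psi$ on $\R^2$ and $2\rho\le\sigma\le t$, define, in the notation of Lemma \ref{lem:twopoint},
\[
\Phi=\langle\partial_1\Psi\rangle,\qquad
\Xi^\sigma[\Psi](z)=\int_{t'>t-\rho}k(z,z')\,\Phi\big(\mu_{t-\sigma}(z),\mu_{t-\sigma}(z')\big)\,dz' .
\]
Then $\Xi_{m,\ell}=\Xi^{\rho_m}[g_m\otimes g_\ell]$ and $\Xi_{\ell,m}=\Xi^{\rho_\ell}[g_\ell\otimes g_m]$. We consider two cases:
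\begin{itemize}
\item $\Psi$ is one of these two tensor products, and $\sigma\lesssim\rho$;
\item $\Psi=\Psi_*:=g_m\otimes g_\ell+g_\ell\otimes g_m$, and $\sigma$ is arbitrary.
\end{itemize}

\emph{Step 1: bounds on $\Phi$.} Put $\fa=\rho^{2\delta}r^{-3}$. By \eqref{eq:blocks}, the derivatives of $\Psi$ of order $j$ are $\lesssim\fa r^{-j}$, and those of $\dot\Psi$ are $\lesssim(D/r)\fa r^{-j}$. Lemma \ref{lem:twopoint} gives
\begin{align}
|\partial_+^i\partial_-^j\Phi|&\lesssim\fa r^{-1-j}\sigma^{-i/4},&&i+j\le2,\label{eq:Phi1}\\
|\partial_+^i\Phi(y)|&\lesssim\fa\sigma^{-i/4}\big(\sigma^{-1/4}+r^{-2}|y^-|\big),&&i\le1.\label{eq:Phi2}
\end{align}
In the first case \eqref{eq:Phi2} follows from \eqref{eq:Phi1}. In the second it is \eqref{eq:G2}.

Let $V_\pm=\Var O^\pm_{t-\sigma}$ and $V_0=\Cov(O^+_{t-\sigma},O^-_{t-\sigma})$. Their $\theta$-derivatives are $\lesssim Dr$ by Lemma \ref{lem:cov}. By \eqref{eq:price},
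\[
\partial_\theta\Phi=\langle\partial_1\tilde\Psi\rangle+\dot V_0\,\partial_+\partial_-\Phi,\qquad
\tilde\Psi=\dot\Psi+\tfrac12\dot V_+\partial_+^2\Psi+\tfrac12\dot V_-\partial_-^2\Psi .
\]
The function $\tilde\Psi$ obeys the same bounds as $\dot\Psi$, and it is symmetric when $\Psi=\Psi_*$. Applying \eqref{eq:G1} to the last term of $\partial_\theta\Phi$, we find that $\partial_\theta\Phi$ satisfies \eqref{eq:Phi1} and \eqref{eq:Phi2} with an extra factor $D/r$.

By \eqref{eq:kmass}, integration against $k$ yields $r^4$ and integration against $\dot k$ yields $r^4\cdot D/r$. Both absorb up to two powers of $\omega$, so we omit these below.

\emph{Step 2: a pointwise bound.} Differentiate $\Xi^\sigma$. If $\partial_\theta$ falls on $k$ or on $\Phi$, use \eqref{eq:Phi2}. If it falls on $\mu^\pm_{t-\sigma}$, use \eqref{eq:Phi1}. With \eqref{eq:dots} and Lemma \ref{lem:incr} we get
\begin{equation}\label{eq:Xi1}
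\begin{aligned}
\|\dot\Xi^\sigma(z)\|_p&\lesssim r^3\fa\big(D\sigma^{-1/4}+r^{-2}\cdot\cD r^2\sigma^{-1/4}\big)+r^3\fa\big(\sigma^{-1/4}\cD+r^{-1}\cdot\cD r\sigma^{-1/4}\big)\\
&\lesssim\rho^{2\delta}\sigma^{-1/4}\cD .
\end{aligned}
\end{equation}

\emph{Step 3: changing the freezing time.} Let $\sigma'$ and $Y$ be as in Lemma \ref{lem:incr}. We have $X_{t-\sigma'}=\mu_{t-\sigma}-Y+O_{t-\sigma}$. So, with $\nu=\mu_{t-\sigma}-\lambda Y$,
\[
\E^{t-\sigma'}\Xi^\sigma-\Xi^{\sigma'}=\int_{t'>t-\rho}k(z,z')\int_0^1\E^{t-\sigma'}\big[\partial_+\Phi(\nu)Y^++\partial_-\Phi(\nu)Y^-\big]\,d\lambda\,dz' .
\]
The field $\nu$ obeys the bounds on $\mu_{t-\sigma}$ in \eqref{eq:dots} and Lemma \ref{lem:incr}. We differentiate and use \eqref{eq:holder}, taking the conditional norm on an undifferentiated factor $Y^\pm$ whenever there is one. The $L_p$ norms of the resulting terms are bounded as follows:
\begin{align*}
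\partial_\theta\text{ on $k$ or $\Phi$:}&\quad r^3\fa\big(\cD\sigma^{-1/2}\cdot\sigma^{5/8}+Dr^{-2}\cdot r^2\sigma^{1/8}\big),\\
\partial_\theta\text{ on $\nu$:}&\quad r^3\fa\,\cD\sigma^{-1/4}\big(\sigma^{-1/4}\cdot\sigma^{5/8}+r^{-1}\cdot r^2\sigma^{1/8}\big),\\
\partial_\theta\text{ on $Y$:}&\quad r^3\fa\big(\sigma^{-1/4}\cdot\cD\sigma^{3/8}+r^{-1}\cdot\cD r\sigma^{1/8}\big).
\end{align*}
The first summand of the first line uses \eqref{eq:Phi2} with $i=1$, and all others use \eqref{eq:Phi1}. Each line is $\lesssim\rho^{2\delta}\sigma^{1/8}\cD$.

The difference $\dot\Xi^\sigma-\E^{t-\sigma'}\dot\Xi^\sigma$ is handled by Lemma \ref{lem:mart}(i) and \eqref{eq:Xi1}. Altogether,
\begin{equation}\label{eq:Xi2}
\Big\|\int\varphi\,\bone_{t\ge S+\sigma'}\big(\dot\Xi^\sigma-\dot\Xi^{\sigma'}\big)\Big\|_p\lesssim\rho^{2\delta}\cD\tn\varphi\big(\sigma^{1/4}T^{1/4}+\sigma^{1/8}T^{3/4}\big).
\end{equation}

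\emph{Step 4: summation.} By \eqref{eq:Xi1} and \eqref{eq:test}, the times $t<S+\rho_m$ contribute $\lesssim\rho^{2\delta+1/2}\cD\tn\varphi$, which is acceptable. For $t\ge S+\rho_m$, one application of \eqref{eq:Xi2} replaces $\Xi_{\ell,m}$ by $\Xi^{\rho_m}[g_\ell\otimes g_m]$. We are left with $\Xi^{\rho_m}[\Psi_*]$, or with half of it if $m=\ell$.

Let $\sigma_i=2^i\rho_m$, and let $\sigma(t)$ be the largest $\sigma_i\le t-S$. Then
\[
\Xi^{\sigma_0}[\Psi_*]=\sum_{i\ge0}\bone_{t\ge S+\sigma_{i+1}}\big(\Xi^{\sigma_i}[\Psi_*]-\Xi^{\sigma_{i+1}}[\Psi_*]\big)+\Xi^{\sigma(t)}[\Psi_*].
\]
Apply \eqref{eq:Xi2} to the terms of the sum, in which only $\sigma_i\le T$ occur. Apply \eqref{eq:Xi1} and the second bound in \eqref{eq:test} to the last term. Both give $N\rho^{2\delta}\cD\tn\varphi T^{1/2}$.
\end{proof}

\subsection{Estimate for $\Lambda$}\label{sec:Lambda}
For $m\ge2$ let $\lambda_m=\sup\{\|\dot\Lambda_m(z)\|_p:\rho_m\le t\le t_*\}$, with $\sup\emptyset=0$. By Lemma \ref{lem:Xi} and \eqref{eq:test},
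\begin{equation}\label{eq:tail}
\Big\|\int\varphi\sum_m\bone_{t\ge S+\rho_m}\dot\cM_m\Big\|_p\lesssim\tn\varphi\Big(\cD T^{1/2}+T^{3/4}\sum_{m:\,\rho_m<T}\lambda_m\Big).
\end{equation}

\begin{lemma}\label{lem:Lambda}
One has $\sum_{m\ge2}\lambda_m\lesssim\cD$.
\end{lemma}
\begin{proof}
Fix $m\ge2$ and $z$. Put $\rho=\rho_m$, $s=t-\rho$, $s_1=t-\rho/2$, $X=X_s(z)$, $Z=Z_s(z)$, and $A=g_m'(X)$. We write $U\approx U'$ if $\|\dot U-\dot U'\|_p\lesssim\cD\rho^{1/8}$. By \eqref{eq:holder}, \eqref{eq:blocks} and \eqref{eq:blockdot}, any $V$ satisfies
\begin{equation}\label{eq:rule}
\|\partial_\theta\E^s[AV]\|_p\lesssim\cD\rho^{-7/8}\|V\|_{2|s}+\rho^{-5/8}\|\dot V\|_p .
\end{equation}
Call $V$ \emph{small} if $\|V\|_{2|s}\lesssim\rho$ and $\|\dot V\|_p\lesssim\cD\rho^{3/4}$. For small $V$ we have $\E^s[AV]\approx0$.

\emph{Step 1: Taylor expansion.} We have
\[
g_m(u(z))=g_m(X)+AZ+Z^2\int_0^1(1-a)\,g_m''(X+aZ)\,da .
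\]
Lemma \ref{lem:nonres} gives $\E^sg_m(X)\approx0$. By \eqref{eq:holder}, Lemma \ref{lem:apriori} and \eqref{eq:dots}, the derivative of the conditional mean of the last term has $L_p$ norm
\[
\lesssim\rho^{5/4}\cdot\cD\rho^{-9/8}+\rho^{5/8}\cdot\cD\rho^{3/8}\cdot\rho^{-7/8}\lesssim\cD\rho^{1/8}.
\]
Next, $Z-Z_{s_1}(z)$ is $\cF_{s_1}$-measurable. By Lemma \ref{lem:nonres}, $|\E^{s_1}A|\lesssim\rho^3$ and $\|\partial_\theta\E^{s_1}A\|_p\lesssim\cD\rho^3$. Hence
\[
\cM_m(z)\approx\E^s[AZ_{s_1}(z)],\qquad
Z_{s_1}(z)=\int_{t'>s_1}k(z,z')\Big(\theta\eta(z')+\sum_\ell g_\ell(u(z'))\Big)dz' .
\]
All integrals below are over $t'>s_1$. The term $\theta\int k\eta$ is small by Assumption \ref{ass:family}(c), \eqref{eq:ktest} and \eqref{eq:kmass}.

\emph{Step 2: the blocks $\ell\le C_0m$.} By Lemma \ref{lem:W} and \eqref{eq:kmass}, the quantity
\[
\sum_{\ell\le C_0m}\int k(z,z')\big(g_\ell(u(z'))-g_\ell(X_s(z'))\big)dz'
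\]
is small. It remains to consider $\int k(z,z')\,\E^s[A\,g_\ell(X_s(z'))]\,dz'$.

The sum of these terms over $\ell<m/C_0$ is $\approx0$ by Lemma \ref{lem:nonres}. For $\ell\sim m$, the part of the integral with $t-t'\ge\rho_{m\vee\ell}/2$ is also $\approx0$. Indeed, we may replace $A$ by $\E^{t'}A$, and Lemma \ref{lem:nonres} applies because $\rho_{m\vee\ell}\ge C_0^{-4}\rho$. What is left is exactly $\sum_{\ell\sim m}\Xi_{m,\ell}(z)$.

\emph{Step 3: the blocks $\ell>C_0m$.} Here $s':=t'-\rho_\ell\ge s$, so we may apply \eqref{eq:decomp} to $g_\ell(u(z'))$. We treat its three terms in turn.

For the first term, put $X'=X_{s'}(z')$. Given $\cF_{s'}$, the pair $(X',X)$ is Gaussian, and the $\theta$-derivatives of its means are $\lesssim\cD$ in $L_p$. Apply Lemma \ref{lem:nonres}, with the roles of $m$ and $\ell$ exchanged, to $\E^{s'}[A\,g_\ell(X')]$ and to $\E^{s'}g_\ell(X')$. It shows that $\E^{s'}\big[A\big(g_\ell(X')-\E^{s'}g_\ell(X')\big)\big]$ is $\lesssim\rho_\ell^2$, with derivative $\lesssim\cD\rho_\ell^2$ in $L_p$. After integration against $k$ and summation over $\ell$, this is $\approx0$.

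For the second term, since $W_\ell(z')$ is $\cF_{t'}$-measurable,
\[
R_\ell:=\E^s\big[A\big(W_\ell(z')-\E^{s'}W_\ell(z')\big)\big]=\E^s\big[(\E^{t'}A-\E^{s'}A)\,W_\ell(z')\big].
\]
Given $\cF_{s'}$, the variable $\E^{t'}A$ is a $\|g_m''\|_\infty$-Lipschitz function of the Gaussian $O_{s'}(z)-O_{t'}(z)$, whose variance is $\lesssim\rho_\ell^{1/2}$. Thus $\|\E^{t'}A-\E^{s'}A\|_{2|s}\lesssim\rho^{-7/8}\rho_\ell^{1/4}$. With \eqref{eq:holder}, \eqref{eq:blockdot} and \eqref{eq:Mcrude}, this gives
\[
|R_\ell|\lesssim\rho^{-7/8}\rho_\ell^{1/4+\delta},\qquad
\|\dot R_\ell\|_p\lesssim\cD\rho^{-7/8}\cdot\rho_\ell^\delta+\rho^{-7/8}\rho_\ell^{1/4}\cdot\cD\rho_\ell^{\delta-1/4}.
\]
By \eqref{eq:kmass}, $\sum_\ell\int kR_\ell\approx0$.

The third term contributes $\E^s[AV]$, where $V=\sum_{\ell>C_0m}\int k\,\cM_\ell$. By \eqref{eq:Mcrude}, $|V|\lesssim\rho$, and the part of $\dot V$ containing $\dot k$ is $\lesssim D\rho^{3/4}$. For the other part apply \eqref{eq:tail} on $[s,t]$, with $\varphi=k(z,\cdot)\bone_{t'>s_1}$. On the support of $\varphi$, the indicators in \eqref{eq:tail} select exactly the blocks $\ell>m$. The boundedly many blocks $m<\ell\le C_0m$ are removed using \eqref{eq:Mcrude}. We obtain
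\[
\|\dot V\|_p\lesssim\cD\rho^{3/4}+\rho\sum_{\ell>m}\lambda_\ell .
\]

\emph{Step 4: conclusion.} Combining the above with \eqref{eq:rule} gives
\[
\lambda_m\lesssim\cD\rho_m^{1/8}+\rho_m^{3/8}\sum_{\ell>m}\lambda_\ell .
\]
So the tails $\Sigma_m=\sum_{\ell\ge m}\lambda_\ell$ satisfy $\Sigma_m\le(1+N\rho_m^{3/8})\Sigma_{2m}+N\cD\rho_m^{1/8}$, and they vanish for $m>m_*$. Since $\sum_m\rho_m^{1/8}<\infty$, iteration yields $\Sigma_2\lesssim\cD$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:wp} and \ref{thm:main}}\label{sec:proof}
\begin{proof}[Proof of Proposition \ref{prop:stab}]
Let $\varphi$ be a test function on $[S,S+T]\subset[0,t_*]$. We bound $\int\varphi\dot B$, where $\dot B=\eta+\sum_m\partial_\theta[g_m(u)]$. The term $\eta$ is covered by Assumption \ref{ass:family}(c).

By \eqref{eq:blockdot} and \eqref{eq:test}, the times $t<S+\rho_m$ contribute at most
\[
N\cD\tn\varphi\sum_m(\rho_m\wedge T)^{3/4}\rho_m^{\delta-5/8}\lesssim\cD\tn\varphi T^{1/8+\delta}.
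\]
For the other times we have $\rho_m<T$, and we use \eqref{eq:decomp}. Its first term contributes $\lesssim\cD\tn\varphi\rho_m^{1/8+\delta}$, by Lemma \ref{lem:mart}(ii) and \eqref{eq:blockdot}. Its second term contributes $\lesssim\cD\tn\varphi\rho_m^{1/4+\delta}T^{1/4}$, by Lemma \ref{lem:mart}(i) and \eqref{eq:Mcrude}. The sum over $m$ of the third terms contributes $\lesssim\cD\tn\varphi T^{1/2}$, by \eqref{eq:tail} and Lemma \ref{lem:Lambda}. Therefore
\[
\Big\|\int\varphi\dot B\Big\|_p\le N_1\big(D+E+\cL(t_*)\big)\tn\varphi T^{1/8+\delta}.
\]
Choose $T_0$ with $N_1T_0^\delta\le1/2$. Splitting an arbitrary interval at $t_*-T_0$ gives
\[
\cL(t_*)\le\cL\big((t_*-T_0)\vee0\big)+\tfrac12\big(D+E+\cL(t_*)\big).
\]
After boundedly many iterations we get $\cL(1)\lesssim D+E$. Now apply \eqref{eq:dots}.
\end{proof}

Let $U[g,\psi]$ denote the solution of \eqref{eq:spde} with a drift $g$ of compact spectrum such that $\|g\|_{\cC^\alpha}\lesssim1$. From now on constants may also depend on $\beta$ and $K$. We apply Proposition \ref{prop:stab} twice with $h=0$ and $\eta=0$, and integrate in $\theta$. Interpolating the initial conditions, with $D=0$, gives
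\begin{equation}\label{eq:S1}
\sup_z\|U[g,\psi](z)-U[g,\tilde\psi](z)\|_p\lesssim\sup_x\|\psi(x)-\tilde\psi(x)\|_p .
\end{equation}
Interpolating the drifts, with $I=\cP_t\tilde\psi$ and $D=\|g-\tilde g\|_{\cC^{\alpha-1}}$, gives
\begin{equation}\label{eq:S2}
\sup_z\|U[g,\tilde\psi](z)-U[\tilde g,\tilde\psi](z)\|_p\lesssim\|g-\tilde g\|_{\cC^{\alpha-1}}\big(1+\|[\tilde\psi]_{\cC^{1/2}}\|_p\big).
\end{equation}
Here Assumption \ref{ass:family}(d) follows from the heat kernel bounds
\[
\|(\cP f)^-\|_p\lesssim\omega(\rho/t)^{1/2}\sup_x\|f(x)\|_p,\qquad|(\cP f)^-|\lesssim\omega\rho^{1/2}t^{-1/4}[f]_{\cC^{1/2}} .
\]
For $r\in(0,1]$, the function $\tilde\psi=\cP_{r^4}\psi$ satisfies $\|\tilde\psi-\psi\|_\infty\lesssim r^{2\beta}\|\psi\|_{\cC^\beta}$ and $[\tilde\psi]_{\cC^{1/2}}\lesssim r^{2\beta-1}\|\psi\|_{\cC^\beta}$. Hence
\begin{equation}\label{eq:S3}
\|g-\tilde g\|_{\cC^{\alpha-1}}\lesssim r\quad\Longrightarrow\quad\sup_z\|U[g,\psi](z)-U[\tilde g,\psi](z)\|_p\lesssim r^{2\beta}.
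\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:wp}]
Since $\|b-b_{\le m}\|_{\cC^{\alpha-1}}\lesssim1/m$, the sequence $u^{(m)}=U[b_{\le m},\psi]$ is Cauchy by \eqref{eq:S3}. Let $u$ be its limit. Fix $\alpha'\in(-3/2,\alpha)$. Lemma \ref{lem:apriori}, used with $\alpha'$, gives
\begin{equation}\label{eq:limit}
\Big\|\int\varphi f(v)\Big\|_q\lesssim\|f\|_{\cC^{\alpha'}}\tn\varphi T^{3/8},\qquad f\in C_b^\infty,
\end{equation}
for $v=u^{(m)}$, and hence for $v=u$.

Put $\cK^f(z)=\int\hk(z,\cdot)f(u)$. For $t'\le t$ let $d=|x-x'|+|t-t'|^{1/2}$. The restrictions of $\hk(z,\cdot)-\hk(z',\cdot)$ to $[0,t']$ and to $[t',t]$ have test norms $\lesssim d^{1/2}$. So \eqref{eq:limit} and Kolmogorov's criterion give $\|\sup_Q|\cK^f|\|_q\lesssim\|f\|_{\cC^{\alpha'}}$. Thus $\cK^{b^j}$ converges uniformly to a continuous field $\cK$, which is the same for all admissible sequences $b^j$.

In the equation for $u^{(m)}$, replacing $b_{\le m}$ by $b_{\le\ell}$ costs at most $N\|b_{\le m}-b_{\le\ell}\|_{\cC^{\alpha'}}$, by \eqref{eq:limit}. Letting $m\to\infty$ and then $\ell\to\infty$ shows that $u=\cP\psi+\cK+\int\hk\,d\xi$. So $u$ has a continuous version, which is a solution. Taking $\varphi=\hk(z,\cdot)$ on $[s,t]$ in \eqref{eq:limit} shows that it is of class $\cV(5/8)$.

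Since $\alpha'<-1$, we have $\|f\|_{\cC^{\alpha'}}\lesssim\|f\|_{L_1(\R)}$. By \eqref{eq:limit}, the measure $A\mapsto\E\int\hk(z,\cdot)\bone_A(u)$ on $\R$ is therefore absolutely continuous. In case (B), $b_{\le m}\to b$ boundedly and almost everywhere. Hence $\cK(z)=\int\hk(z,\cdot)b(u)$, and $u$ is the mild solution of \cite{GP}.

Finally, let $\psi$ be deterministic and let $\bar u$ be another solution of class $\cV(5/8)$. We use \cite[Theorem 2.6]{BM}: for $b\in\cC^\alpha$ with $\alpha>-3/2$ and bounded measurable $\psi$, all weak solutions of class $\cV(5/8)$ with periodic boundary conditions have the same law. (That paper uses $\frac12\Delta$, which is equivalent by rescaling.)

Let $O=\int\hk\,d\xi$. By the definition of a solution, $O$ is the limit in probability of one and the same sequence of measurable functionals of $u$ and of $\bar u$. So $(u,O)$ and $(\bar u,O)$ have the same law. By construction $u$ is a measurable function of $\xi=(\partial_t-\Delta)O$. Hence $\bar u$ is the same function of $\xi$.
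\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $n$ is large. For bounded $n$, the moments of $u$ and $u^n$ are at most $N(1+\max_x\|\psi^n(x)\|_p)$, which suffices.

Take a dyadic $m_n\in[n^{1/2+\eps/16},2n^{1/2+\eps/16})$, and set
\[
g=(b^n)_{\le m_n},\qquad f=b^n-g,\qquad\tilde\psi=\cP_{n^{-2}}\psi .
\]
In both cases (A) and (B), $\|g\|_{\cC^\alpha}\lesssim1$ and $\|b-g\|_{\cC^{\alpha-1}}\lesssim n^{-1/2}$. So \eqref{eq:S1} and \eqref{eq:S3} give
\[
\sup_z\|u(z)-U[g,\tilde\psi](z)\|_p\lesssim n^{-\beta}.
\]

To compare $U[g,\tilde\psi]$ with $u^n$, we use \eqref{eq:family} with
\[
\dot k=\hk^n-\hk,\qquad\dot g=0,\qquad\eta=f(u^n),\qquad I=(1-\theta)\cP_t\tilde\psi(x)+\theta\int\pi_z(x')\psi^n(x')\,dx',
\]
where $\pi_z(x')=\hk^n(z,(-h,x'))$. At $\theta=0$ the solution is $U[g,\tilde\psi]$. At $\theta=1$ it is $u^n$, by \eqref{eq:mildscheme}. It remains to verify Assumption \ref{ass:family} with
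\[
D=Nn^{-1/2},\qquad E=N\Big(n^{-\beta}+\max_{x\in\Pi_n}\|\psi(x)-\psi^n(x)\|_p\Big).
\]

Part (a) is clear. Part (b) holds with $m_*=2m_n$, because $\rho_{m_*}\gtrsim n^{-2+\eps/4+\eps^2/16}$.

For (c), first note that $\|f\|_\infty\lesssim1$. This is clear in case (B), and in case (A) it follows by summing \eqref{eq:osc} over the blocks of $f$. One step of \eqref{eq:scheme} adds an independent Gaussian of variance $v=c/(2n)$. Since $f$ has spectrum in $\{|\zeta|\ge m_n\}$ and $m_n^2v\gtrsim n^{\eps/8}$, the bound \eqref{eq:osc} gives $|\E^{t-2h}\eta(z)|\lesssim n^{-1}$ for $t\ge2h$. We use \eqref{eq:test} for $t<S+2h$, and Lemma \ref{lem:mart}(i) with $\rho=2h$ for $t\ge S+2h$. This yields
\[
\Big\|\int\varphi\eta\Big\|_p\lesssim\tn\varphi\big((h\wedge T)^{3/4}+\bone_{T\ge2h}h^{1/2}T^{1/4}+n^{-1}T^{3/4}\big)\lesssim\tn\varphi h^{1/4}T^{1/2}.
\]

For (d), write
\[
\dot I(z)=\int\big(\pi_z(x')-p_t(x-x')\big)\big(\tilde\psi(x')-\tilde\psi(x)\big)dx'+\int\pi_z(x')(\psi^n-\tilde\psi)(x')\,dx' .
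\]
By Lemma \ref{lem:kernel}, the first term is $\lesssim[\tilde\psi]_{\cC^{1/2}}h^{1/4}\big(1\wedge(h/t)^{1/4}\big)$. The second has $L_p$ norm $\lesssim E$. For a $\rho$-pair with $\rho\ge h$, its increment has $L_p$ norm $\lesssim E\omega(\rho/t)^{1/2}$, because $\|\pi_z-\pi_{z'}\|_{L_1}\lesssim\omega(\rho/t)^{1/2}$. This proves the two bounds on $\dot I$.

The bound on $I^-=(\cP\tilde\psi)^-+\theta\dot I^-$ follows, since $D\|[\tilde\psi]_{\cC^{1/2}}\|_p\lesssim n^{-\beta}$ and $D\lesssim\rho^{1/4}$. Proposition \ref{prop:stab} now gives \eqref{eq:main}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sharp}}
\begin{proof}[Proof of (i)]
We reduce to the linear situation of \cite{DG}. Let $\mathcal G$ be generated by $\cF_{t-h}$ and the values of $\xi$ on the cells, and let $G=\int_{t'>t-h}\hk(z,z')\,\xi(dz')$. By Theorem \ref{thm:wp}, $u_t(x)-\cP_hu_{t-h}(x)-G$ has $L_2$ norm $\lesssim h^{5/8}$. Therefore
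\[
\|u_t(x)-U\|_2\ge\|G-\E(G|\mathcal G)\|_2-Nh^{5/8}.
\]
The first term on the right is the $L_2([t-h,t]\times\T)$ distance between $\hk(z,\cdot)$ and its cell averages. These averages are at most $2n$. On the other hand, for a small constant $c_2>0$ we have $\hk(z,z')\ge4n$ on the set $\{0<t-t'\le c_2h,\ |x-x'|\le(t-t')^{1/2}\}$. This set has measure $\asymp h^{3/2}$. So the distance is $\gtrsim nh^{3/4}\asymp n^{-1/2}$, which dominates $h^{5/8}$.
\end{proof}

\begin{proof}[Proof of (ii)]
By embedding we may assume $\alpha\in(-2,-3/2)$. Choose $\nu>0$ with $\gamma:=(1+2\nu)(\alpha+2)<1/2$. Put $L=\lceil n^{1/2+\nu}\rceil$, $a=L^{-\alpha-2}$, and
\[
V(y)=La\big(\cos Ly+\cos(L+1)y\big),\qquad b=V' .
\]
Then $\|b\|_{\cC^\alpha}\lesssim1$, $\|b^n\|_\infty\lesssim n^{-1}$, and $a^2\asymp n^{-\gamma}$.

Let $\Theta$ be uniform on $[0,2\pi)$. Let $w$ be an independent centred Gaussian field on $\T$ with covariance $\sum_{j\ne0}e^{2\pi\mathrm ij(x-y)}/(8\pi^2j^2)$. Then $w-w(0)$ is $2^{-1/2}$ times a Brownian bridge. Put $Y=2\int_\T V(\Theta+w(x))\,dx$, and let $\psi$ have the law of $\Theta+w$ reweighted by $e^Y/\E e^Y$.

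This is the Gibbs measure of the gradient system \eqref{eq:spde}, compare \cite[Section 8.6]{DPZ}. It is invariant for $u$ modulo constants in $2\pi\Z$. Indeed, this holds for the spectral Galerkin truncations, which are finite dimensional gradient diffusions, and it passes to the limit because $b$ is smooth and periodic.

For a Brownian motion $W$, It\^o's formula for $e^{\mathrm iLW}$ shows that $L\int_0^{1/2}e^{\mathrm iLW_x}dx$ has Gaussian tails, uniformly in $L$ (compare \cite{CG}). On each half of $\T$, the law of the bridge has a bounded density with respect to Wiener measure. Hence $Y/a$ has Gaussian tails, uniformly in $n$. In particular $\E e^Y\to1$, and $\psi$ has the required moment bounds.

Averaging over $\Theta$ gives $\E\cos\Theta=\E[Y\cos\Theta]=0$ and
\[
\tfrac12\E[Y^2\cos\Theta]=L^2a^2\iint_{\T^2}\exp\Big(-\tfrac12\Var\big((L+1)w(y)-Lw(x)\big)\Big)\,dx\,dy\asymp a^2 ,
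\]
because the variance equals $\frac12L(L+1)|x-y|(1-|x-y|)+\frac1{24}$. The remainder in the expansion of $e^Y$ contributes $O(a^3)$. Thus $e_n:=\E\cos\int_\T\psi\asymp n^{-\gamma}$.

Let $t\ge1/2$ be a grid time, and write $[\,\cdot\,]_n$ for the average over $\Pi_n$. By invariance, the spatial increments of $\psi$ and $u_t$ have $L_2$ norms $\lesssim|x-y|^{1/2}$. So their grid averages and their integrals differ by $O(n^{-1/2})$ in $L_2$. Invariance then gives
\[
\E\cos[u_t]_n=e_n+O(n^{-1/2}).
\]
Averaging \eqref{eq:scheme} gives $[u^n_t]_n=[\psi]_n+\xi([0,t]\times\T)+O(n^{-1})$, and so
\[
\E\cos[u^n_t]_n=e^{-t/2}e_n+O(n^{-1/2}).
\]
Since the cosine is $1$-Lipschitz, we conclude that
\[
\max_{x\in\Pi_n}\|u_t(x)-u^n_t(x)\|_2\ge(1-e^{-1/4})e_n-Nn^{-1/2}\gtrsim n^{-\gamma}.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}
\bibitem{AGK} L.~Anzeletti, M.~Gerencs\'er, H.~Kremp. Overcoming the spatial order barrier for nonlinear SPDEs with additive space-time white noise. arXiv:2608.28727.
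\bibitem{ABLM} S.~Athreya, O.~Butkovsky, K.~L\^e, L.~Mytnik. Well-posedness of stochastic heat equation with distributional drift and skew stochastic heat equation. \emph{Comm. Pure Appl. Math.} 77 (2024), 2708--2777.
\bibitem{BZ} S.~K.~Bounebache, L.~Zambotti. A skew stochastic heat equation. \emph{J. Theoret. Probab.} 27 (2014).
\bibitem{BDG} O.~Butkovsky, K.~Dareiotis, M.~Gerencs\'er. Optimal rate of convergence for approximations of SPDEs with nonregular drift. \emph{SIAM J. Numer. Anal.} 61 (2023). arXiv:2110.06148.
\bibitem{BM} O.~Butkovsky, L.~Mytnik. Weak uniqueness for singular stochastic equations. arXiv:2405.13780.
\bibitem{CG} R.~Catellier, M.~Gubinelli. Averaging along irregular curves and regularisation of ODEs. \emph{Stochastic Process. Appl.} 126 (2016), 2323--2366.
\bibitem{DPZ} G.~Da Prato, J.~Zabczyk. \emph{Ergodicity for Infinite Dimensional Systems}. Cambridge University Press, 1996.
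\bibitem{DG} A.~M.~Davie, J.~G.~Gaines. Convergence of numerical schemes for the solution of parabolic stochastic partial differential equations. \emph{Math. Comp.} 70 (2001), 121--134.
\bibitem{DR} A.~Debussche, M.~Romito. Existence of densities for the 3D Navier--Stokes equations driven by Gaussian noise. \emph{Probab. Theory Related Fields} 158 (2014).
\bibitem{DD} F.~Delarue, R.~Diel. Rough paths and 1d SDE with a time dependent distributional drift: application to polymers. \emph{Probab. Theory Related Fields} 165 (2016).
\bibitem{DGK} A.~Djurdjevac, M.~Gerencs\'er, H.~Kremp. Higher order approximation of nonlinear SPDEs with additive space-time white noise. arXiv:2406.03058.
\bibitem{GHR} L.~Gouden\`ege, E.~M.~Haress, A.~Richard. Numerical approximation of the stochastic heat equation with a distributional reaction term. arXiv:2405.08201.
\bibitem{Gy} I.~Gy\"ongy. Lattice approximations for stochastic quasi-linear parabolic partial differential equations driven by space-time white noise II. \emph{Potential Anal.} 11 (1999), 1--37.
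\bibitem{GP} I.~Gy\"ongy, \'E.~Pardoux. On quasi-linear stochastic partial differential equations. \emph{Probab. Theory Related Fields} 94 (1993), 413--425.
\bibitem{Le} K.~L\^e. A stochastic sewing lemma and applications. \emph{Electron. J. Probab.} 25 (2020).
\end{thebibliography}

\end{document}
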